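\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cind}{\textrm{c-}\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\lu}{\mathfrak{u}}
\newcommand{\lr}{\mathfrak{r}}
\newcommand{\bg}{\overline{\mathfrak{g}}}
\newcommand{\bt}{\overline{\mathfrak{t}}}
\newcommand{\Tu}{\overline{T}{}^{\mathrm{un}}}
\newcommand{\buil}{\mathcal{B}}
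\newcommand{\M}{\mathcal{M}}
\newcommand{\KT}{\mathsf{K}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{egr}[theorem]{Example}
\newenvironment{example}{\begin{egr}}{\hfill\qedsymbol\end{egr}}
\numberwithin{equation}{section}

\begin{document}

\title[Types for toral supercuspidal representations]{Types on maximal compact subgroups for toral supercuspidal representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture of unicity of types, with counterexamples among the toral supercuspidal representations of $\Sp_{12}$, of $G_2$ and of inner forms of $\SL_n$. For a simply connected semisimple $p$-adic group with $p$ large, and a toral datum whose smallest depth is at least $1$, we classify all types on maximal compact subgroups: their conjugacy classes correspond to the vertices of the building fixed by the torus. We also prove, under an explicit condition on the residue field, that the conjecture holds whenever this depth is at least $2$. Neither constant can be lowered.
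\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple group over a nonarchimedean local field $F$, with residue field of order $q$ and odd characteristic $p$. A \emph{type} for an irreducible supercuspidal representation $\pi$ of $G$ is an irreducible representation of a compact open subgroup that occurs in $\pi$ and in no other irreducible representation of $G$ \cite{BK}. The construction of J.~Adler \cite{Adler} and J.K.~Yu \cite{Yu} produces supercuspidal representations $\pi=\cind_\KT^G\kappa$ together with a type $(\KT,\kappa)$. Inducing $\kappa$ to a maximal compact subgroup containing $\KT$ gives another type. The conjecture of \emph{unicity of types}, as formulated by P.~Latham and M.~Nevins \cite{LN}, predicts that every type for $\pi$ on a maximal compact subgroup is conjugate to one of these.

Unicity was proved for $\GL_2$ by G.~Henniart \cite{Henniart} and for $\GL_n$ by V.~Pa\v{s}k\={u}nas \cite{Paskunas}. Latham proved it for essentially tame representations of $\SL_n$ \cite{LathamSL} and in depth zero \cite{Latham0}. For inner forms of $\GL_n$, Y.~Yamamoto \cite{Yamamoto} proved uniqueness up to conjugacy under an unramifiedness hypothesis, and gave an example showing that this uniqueness needs some hypothesis. The stronger statement that each maximal compact subgroup carries at most one type for $\pi$, called \emph{strong unicity}, was shown to fail for $\Sp_4$ in \cite{LN}, by means of types that are all induced from conjugates of $\kappa$.

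We work with the \emph{toral} supercuspidal representations of \cite{LN}. These come from twisted Levi sequences, of any length, that begin with an anisotropic maximal torus $T$. Write $r_0$ for the smallest depth in the datum, $\buil^T$ for the set of fixed points of $T$ in the building, and $c_T$ for the simplicial radius of $\buil^T$. The main theorem of \cite{LN} is that unicity holds if $r_0>2c_T$. The sequel \cite{LN2} gives two criteria that exclude types from parts of the restriction of a general tame supercuspidal representation, and leaves the conjecture open.

Our first result (Section~\ref{S:failure}) is that a hypothesis on the depth cannot be avoided.

\begin{theorem*}
The conjecture of unicity of types is false. It fails for toral supercuspidal representations
\begin{enumerate}
\item of $\Sp_{3n}(F)$ with $r_0=1-3/n$, where $n\geq4$ is a power of $2$ and $p$ is any odd prime;
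\item of $G_2(F)$ with $r_0=2/3$, where $p\geq5$ and $q\equiv2\pmod3$;
\item of $\SL_m(D)$ with $r_0=2-5/m$, where $m\geq6$ is prime to $5$, $D$ is a central division algebra of degree $m-1$ over $\Q_p$, and $p$ is large.
\end{enumerate}
\end{theorem*}

The next (Theorem~\ref{T:classification}) gives the statement that replaces the conjecture.

\begin{theorem*}
Let $F$ be a finite extension of $\Q_p$, with $p$ large in terms of $[F:\Q_p]$ and the absolute root system of $G$. Suppose $r_0\geq1$. Then the conjugacy classes of types for $\pi$ on maximal compact subgroups of $G$ are in bijection with the vertices of $\buil^T$. The types predicted by the conjecture correspond to the vertices fixed by $\KT$.
\end{theorem*}

The third (Theorems~\ref{T:radius} and \ref{T:unicity}) replaces $2c_T$ by an absolute constant. Here $h$ is the largest Coxeter number of a component of the absolute root system.

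\begin{theorem*}
Suppose that $p$ is very good and $q\geq2h$; for example, that $p>2h$. Then $c_T\leq1$ for every tame anisotropic maximal torus $T$, and unicity holds for every toral supercuspidal representation with $r_0\geq2$. If $G$ is split of classical type, it holds as soon as $r_0>1$.
\end{theorem*}

The examples (3) show that the constant $2$ is optimal, and the examples (1) show that the constant $1$ is optimal for split classical groups. Example~\ref{Ex:below1} shows that Theorem~\ref{T:classification} does not extend to any range $r_0\geq r$ with $r<1$.

To locate types we perturb the characters in the datum, an idea that we take from \cite{Paskunas,LN,LN2}. Doing so at every depth below $r_0$ shows that a type can only arise from a vertex that $T$ fixes to leading order. The main new step is to bound the distance to such a vertex. For this we use the norms to $T$ of the elements $\alpha^\vee(1-z\varpi_E)$, where $\varpi_E$ is a uniformizer of the splitting field. After clearing denominators they act on the Lie algebra by polynomials in $z$ of small degree, and these polynomials separate the roots. The products that appear were suggested by the formulas for twisted vertex operators \cite{Lepowsky}. The same polynomials show that the stabilizer of any vertex of $\buil^T$ is coisotropic in the sense of the orbit method, and this produces the new types.

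Sections~\ref{S:notation} and \ref{S:construction} fix notation and summarize the construction. Section~\ref{S:equivalence} determines which perturbations of the inducing data occur in $\pi$, and Section~\ref{S:stabilizers} proves the bound on fixed points. We apply these to the Mackey decomposition in Section~\ref{S:Mackey}, where we prove the unicity theorem. The classification is in Section~\ref{S:classification} and the counterexamples are in Section~\ref{S:failure}. Those for $\Sp_{3n}$ and $G_2$ need only Section~\ref{S:construction} and Lemma~\ref{L:Mackey}.

We do not classify the types when $r_0<1$, and we do not treat data that are not toral. Our classification also relies on the exponential map, and it would be interesting to have it for small $p$.

\section{Notation}\label{S:notation}

Let $\OO$, $\PP$, $\varpi$ and $k$ be the integer ring, maximal ideal, a uniformizer and the residue field of $F$. The valuation $\nu$ satisfies $\nu(\varpi)=1$ on all extensions of $F$. Let $\Lambda$ be a character of $F$ that is trivial on $\PP$ but not on $\OO$.

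Let $G=\mathbf G(F)$, with $\mathbf G$ semisimple and simply connected, with Lie algebra $\g$ and building $\buil$. The maximal compact subgroups of $G$ are the stabilizers $G_y$ of the vertices $y$. For $H\subseteq G$ we put $H_y=H\cap G_y$. We use the Moy--Prasad filtrations $G_{y,a}$ and $\g_{y,a}$, and for $a>0$ we identify $G_{y,a}/G_{y,a+}$ with $\g_{y,a:a+}=\g_{y,a}/\g_{y,a+}$.

Fix an anisotropic maximal torus $T=\mathbf T(F)$ whose splitting field $E$ is tamely ramified. Let $\lt$ be its Lie algebra, $X_*$ its cocharacter lattice and $\Phi=\Phi(\mathbf G,\mathbf T)$. The group $T/T_{0+}$ is finite of order prime to $p$. Let $\Gamma=\Gal(E/F)$, and let $w$ generate its inertia subgroup $I$, of order $e$. Choose a uniformizer $\varpi_E$ with $w\varpi_E=\zeta\varpi_E$, where $\zeta$ is a primitive $e$th root of unity. Fix an inner product invariant under $\Aut(\Phi)$. Write $\mu_I$ for the average of a weight $\mu$ over $I$, and put $N\alpha^\vee=\sum_{j=0}^{e-1}w^j\alpha^\vee$. Then
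\begin{equation}\label{E:positive}
\langle\alpha,N\alpha^\vee\rangle=2e\,|\alpha_I|^2/|\alpha|^2\geq0\qquad(\alpha\in\Phi).
\end{equation}

Let $x\in\buil$ be the point attached to $T$. It is the only $\Gamma$-fixed point of the apartment of $\mathbf T$ over $E$, hence the barycentre of a $\Gamma$-orbit of special vertices. So the jumps of the filtrations at $x$ lie in $\ep\Z$, where $\ep=|\Aut(\Phi)|^{-2}$.

For $y\in\buil$, choose an apartment containing $x$ and $y$, with maximal split torus $\mathbf S$. Let $c(y)$ be the largest value of $\chi(y-x)$ as $\chi$ runs over the weights of $\mathbf S$ in $\g$. The simplicial radius of \cite{LN} is $c_T=\sup\{c(y)\mid y\in\buil^T\}$. Comparing affine roots at $x$ and $y$ gives, for all $a$,
\begin{equation}\label{E:close}
c(y)\leq1\quad\Longrightarrow\quad G_{x,1}\subseteq G_y\ \text{ and }\ \g_{x,a+1}\subseteq\g_{y,a}\subseteq\g_{x,a-1}.
\end{equation}

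We will state explicitly when either of the following hypotheses is in force. The second implies the first.
\begin{itemize}
\item[(H1)] The prime $p$ is very good for $\Phi$ (it is good, and prime to $n+1$ for each component of type $A_n$), and $q\geq2h$.
\item[(H2)] The field $F$ is finite over $\Q_p$, and $p$ exceeds a bound depending only on $\Phi$ and $[F:\Q_p]$, described in Section~\ref{S:classification}.
\end{itemize}

\section{Toral supercuspidal representations}\label{S:construction}

A \emph{toral datum} $\Psi$ consists of tame twisted Levi subgroups $T=G^0\subsetneq\cdots\subsetneq G^d=G$ and, for $0\leq i<d$, a $G^{i+1}$-generic character $\phi_i$ of $G^i$ of depth $r_i$, where $0<r_0<\cdots<r_{d-1}$. Genericity means that $\phi_i$ is given on $G^i_{x,r_i}$ by a $G^i$-invariant linear form $X_i$ of depth $-r_i$, whose value on each coroot of $G^{i+1}$ not belonging to $G^i$ has valuation $-r_i$. There is one further condition, which is automatic in our examples by \cite[Lemma 8.1]{Yu}. Put $s_i=r_i/2$ and
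\[
\KT=TG^1_{x,s_0}\cdots G^d_{x,s_{d-1}},\qquad \HH=T_{0+}G^1_{x,s_0+}\cdots G^d_{x,s_{d-1}+},
\]
and let $\J=\KT\cap G_{x,0+}$, so that $\KT/\J=T/T_{0+}$. The datum determines a representation $\kappa=\kappa(\Psi)$ of $\KT$ for which $\pi=\pi(\Psi)=\cind_\KT^G\kappa$ is irreducible and supercuspidal. We need the following properties; see \cite[\S\S4, 9, 11]{Yu} and \cite[\S3]{HM}, as well as \cite{Fintzen}.
\begin{itemize}
\item[(Y1)] Each $\phi_i$ determines a character $\hat\phi_i$ of $G^i_{x,0+}G_{x,s_i+}$. It agrees with $\phi_i$ on $G^i_{x,0+}$ and is trivial on $G_{x,r_i+}$ and along the root spaces outside $G^i$. The restriction of $\kappa$ to the normal subgroup $\HH$ is a multiple of $\theta=\prod_i\hat\phi_i$.
\item[(Y2)] The group $\J/\HH$ is the $k$-vector space $\bigoplus_i\g^{i+1}_{x,s_i:s_i+}/\g^i_{x,s_i:s_i+}$. The pairing $\theta([\,\cdot\,,\cdot\,])$ on it is $\Lambda$ composed with a nondegenerate alternating $k$-bilinear form, given on the $i$th summand by $X_i([\,\cdot\,,\cdot\,])$. The restriction of $\kappa$ to $\J$ is the unique irreducible representation of $\J$ containing $\theta$.
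\item[(Y3)] Every element of $G$ that intertwines $\theta$ lies in $\KT$.
\end{itemize}

\section{Results on perturbed data}\label{S:equivalence}

Let $\xi$ be a character of $T$ that is trivial on $T_{r_0}$. Replacing $\phi_0$ by $\xi\phi_0$ gives a toral datum $\Psi_\xi$ with the same groups. Extend $\xi$ to $TG_{x,s_0}$ trivially along the root spaces, and let $\overline\xi$ be the restriction of this extension to $\KT$. If $\xi$ is trivial on $T_a$ for some $a>0$, then $\overline\xi$ is trivial on $\KT\cap G_{x,a}$. We recall \cite[Lemma 4.2 and Proposition 4.3]{LN}, which rest on \cite{HM}.

\begin{lemma}[Latham--Nevins]\label{L:LN}
We have $\kappa(\Psi_\xi)=\overline\xi\kappa$, and $\pi(\Psi_\xi)\cong\pi$ only if $\xi$ is trivial.
\end{lemma}

\begin{cor}\label{C:twist}
If an irreducible representation of $\KT$ occurs in $\pi$ and contains the character $\theta\overline\xi$ of $\HH$, then it is $\kappa$, and $\xi$ is trivial on $T_{0+}$.
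\end{cor}

\begin{proof}
By (Y2) the representation contains the irreducible representation $\Res_\J\overline\xi\kappa$. Since $\KT/\J$ is abelian, it equals $\overline{\xi\xi'}\kappa$ for a character $\xi'$ of $T/T_{0+}$. Frobenius reciprocity gives $\pi(\Psi_{\xi\xi'})\cong\pi$, so $\xi\xi'=1$.
\end{proof}

We extend this to the subgroups $\HH_a=\HH\cap G_{x,a}$, by successive approximation in the manner of \cite{Adler,Yu}.

\begin{lemma}\label{L:conjugate}
Let $0<a<r_0$, and let $\chi$ be a character of $\HH_a/\HH_{a+}$ that is trivial on $T_a$. Then the characters $\theta$ and $\theta\chi$ of $\HH_a$ are conjugate under the normalizer of $\HH_a$ in $G$.
\end{lemma}

\begin{proof}
Let $i$ be the number of indices $j$ with $s_j<a$. Then
\[
\HH_a=G^i_{x,a}G^{i+1}_{x,s_i+}\cdots G^d_{x,s_{d-1}+},\qquad \HH_a/\HH_{a+}=\g^i_{x,a:a+}.
\]
The group $G^i_{x,0+}$ normalizes $\HH_a$ and acts trivially on this quotient. So the characters $\chi$ of the quotient for which $\theta\chi$ is $G^i_{x,0+}$-conjugate to $\theta$ form a group. It suffices to show that their common kernel lies in $\lt_{a:a+}$.

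Let $j<i$, $g\in G^{j+1}_{x,r_j-a}$ and $u\in\HH_a$, so that $[g,u]\in G_{x,r_j}$. For $l<j$ we have $\hat\phi_l([g,u])=1$ because $r_l<r_j$. For $l>j$ the same holds because $g$ and $u$ both lie in the domain of $\hat\phi_l$. Hence
\[
\theta(gug^{-1})=\theta(u)\,\Lambda\bigl(X_j([\bar g,\bar u])\bigr),
\]
where the bars denote images in Moy--Prasad quotients. By genericity, $X_j([\,\cdot\,,\cdot\,])$ induces a perfect pairing between the graded pieces of $\g^{j+1}/\g^j$ of depths $r_j-a$ and $a$. So an element of the common kernel that lies in $\g^{j+1}_{x,a:a+}$ lies in $\g^j_{x,a:a+}$. Apply this for $j=i-1,\ldots,0$.
\end{proof}

\begin{proposition}\label{P:perturb}
Let $0<a<r_0$, and let $\chi$ be a character of $\HH_a/\HH_{a+}$. If $\theta\chi$ occurs in $\Res_{\HH_a}\pi$, then $\chi$ is trivial on $T_a$.
\end{proposition}

\begin{proof}
Choose a character $\xi$ of $T$ that agrees with $\chi$ on $T_a$. By Lemma~\ref{L:conjugate} for $\Psi_\xi$, the character $\theta\overline\xi$ of $\HH_a$ occurs in $\pi$. If $\HH_a\neq\HH$, let $b<a$ be the jump with $\HH_{b+}=\HH_a$. The $\theta\overline\xi$-eigenspace of $\HH_{b+}$ is stable under $\HH_b$, so it contains a character $\theta\overline\xi\chi'$ of $\HH_b$ with $\chi'$ trivial on $\HH_{b+}$. Multiply $\xi$ by a character of $T$ that agrees with $\chi'$ on $T_b$; this does not change $\xi$ on $T_a$. By the lemma again, $\theta\overline\xi$ now occurs in $\Res_{\HH_b}\pi$. After finitely many steps $\theta\overline\xi$ occurs in $\Res_\HH\pi$, and Corollary~\ref{C:twist} shows that $\xi$ is trivial on $T_a$.
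\end{proof}

\section{Fixed points of anisotropic tori}\label{S:stabilizers}

\begin{definition}
The torus $T$ \emph{fixes $y\in\buil$ to leading order} if $T\subseteq G_yG_{x,0+}$ and $T_a\subseteq G_yG_{x,a+}$ for all $0<a<1$.
\end{definition}

Our aim is to show that this forces $c(y)\leq1$. Choose a finite Galois extension of $F$, containing $E$, over which $x$ is hyperspecial. Let $\overline G$ be the reductive quotient at $x$ over this field, with scalars extended to $\bar k$. It is simply connected with root system $\Phi$. Let $\overline T$ be the reduction of $\mathbf T$, and let $\bg$ and $\bt=X_*\otimes\bar k$ be the Lie algebras. The subtorus $\Tu$ with cocharacter lattice $X_*^I$ is the reduction of the maximal unramified subtorus of $\mathbf T$. It is defined over $k$, and $\Tu(k)$ lifts to a subgroup of $T$.

For a weight $\mu$, let $\|\mu\|$ be the maximum of $|\sum_{\gamma\in O}\langle\mu,\gamma^\vee\rangle|$ over the $I$-orbits $O\subseteq\Phi$. This depends only on the restriction of $\mu$ to $X_*^I$. The same formula defines a $\Gamma$-invariant, integer-valued norm on $\Hom(X_*^I,\Z)$.

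\begin{lemma}\label{L:norm}
Each root $\beta$ has $\|\beta\|\leq2h-2$. If a weight $\mu$ is trivial on $\Tu(k)$ and $\|\mu\|<q-1$, then $\mu_I=0$.
\end{lemma}

\begin{proof}
Choose positive roots so that $\beta$ is dominant. Then $\|\beta\|$ is at most $\sum_{\gamma>0}\langle\beta,\gamma^\vee\rangle$, which is twice the height of $\beta$. A character of $\Tu$ that is trivial on $\Tu(k)$ has the form $q\varphi(\mu')-\mu'$, where $\varphi$ is the automorphism of finite order given by Frobenius. Its norm is at least $(q-1)\|\mu'\|$, and the second claim follows.
\end{proof}

Given $y$, choose $\mathbf S$ as in Section~\ref{S:notation}. It reduces to a subtorus of $\overline G$, so $y-x\in X_*(\mathbf S)\otimes\mathbb R$ defines a Galois-stable grading $\bg=\bigoplus_{b\in\mathbb R}\bg^{\,b}$, whose top degree is $c(y)$. Let $\overline Q$ be the parabolic subgroup with Lie algebra $\bg^{\geq0}$. It preserves each $\bg^{\geq b}$ and contains the image of $G_x\cap G_y$. For $\alpha\in\Phi$ define
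\[
t_\alpha(z)=\prod_{j=0}^{e-1}(w^j\alpha^\vee)(1-\zeta^jz)\in\overline T(\bar k[[z]]).
\]

\begin{lemma}\label{L:loop}
Assume \textup{(H1)}, and suppose that $T$ fixes $y$ to leading order.
\begin{enumerate}
\item The torus $\Tu$ lies in $\overline Q$.
\item The coefficient of $z^n$ in $\Ad t_\alpha(z)$ maps $\bg^{\geq b}$ into $\bg^{\geq b-n/e}$, for all $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each Bruhat cell of a flag variety of $\overline G$ is, $\overline T$-equivariantly, a product of root groups. So the stabilizer $\overline T\cap\overline Q$ of the point $\overline Q$ is an intersection of kernels of roots. It contains $\Tu(k)$, because $T\subseteq G_yG_{x,0+}$. By Lemma~\ref{L:norm} these roots are trivial on $\Tu$.

(2) Let $\bt(n)$ be the $\zeta^{-n}$-eigenspace of $w$ on $\bt$. By Galois descent it is spanned by the reductions of the elements $\varpi_E^{-n}Y$ with $Y\in\lt_{n/e}$. We claim that
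\begin{equation}\label{E:graded}
\bt(n)\subseteq\bg^{\geq-n/e}\qquad(n\geq0).
\end{equation}
For $n=0$ this follows from (1). For $0<n<e$, put $a=n/e$. The image of $G_{x,a}\cap G_y$ in $\g_{x,a:a+}$ is the sum of the weight spaces of $\mathbf S$ with $a+\chi(y-x)\geq0$, and by hypothesis it contains $\lt_{a:a+}$. This gives \eqref{E:graded} for such $n$. The rest follows from $\bt(n+e)=\bt(n)$.

Since $p$ is very good, there is a $\overline G$-equivariant morphism $\mathcal L\colon\overline G\to\bg$ with $\mathcal L(1)=0$ whose differential at $1$ is the identity; see \cite[\S9]{BR} or \cite[Lemma C.3]{BKV}. It maps $\overline T$ into $\bt$. Extend $w$ to an automorphism of $\overline G$. Its $e$th power is inner, so by averaging we may assume that $\mathcal L$ commutes with $w$. As $w(t_\alpha(z))=t_\alpha(\zeta^{-1}z)$, we obtain
\[
\mathcal L(t_\alpha(z))=\sum_{n\geq1}Y_nz^n\qquad\text{with }Y_n\in\bt(n).
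\]
The map $\mathcal L$ is invertible on formal neighbourhoods. Write $\Ad\circ\mathcal L^{-1}=\sum_lA_l$, where $A_l\colon\bg\to\End(\bg)$ is an equivariant polynomial map, homogeneous of degree $l$. Substitute $\sum Y_nz^n$, writing each $Y_n$ in a basis of weight vectors for $\mathbf S$. By equivariance, each monomial contributes an operator whose degree is the sum of the degrees of its factors. For a monomial contributing to $z^n$ this sum is at least $-n/e$, by \eqref{E:graded}.
\end{proof}

\begin{theorem}\label{T:radius}
Assume \textup{(H1)}. If $T$ fixes $y$ to leading order, then $c(y)\leq1$. In particular $c_T\leq1$.
\end{theorem}

\begin{proof}
Put $c=c(y)$; we may assume $c>0$. Write $Y=\sum_\gamma Y_\gamma$ for the decomposition of $Y\in\bg$ under $\overline T$, where $\gamma\in\Phi\cup\{0\}$. Let $\Sigma$ be the set of roots $\gamma$ such that $Y_\gamma\neq0$ for some $Y\in\bg^{\,c}$. It is stable under $\Gamma$, and it is nonempty because the elements of $\bg^{\,c}$ are nilpotent. Choose $\alpha\in\Sigma$ of maximal length. For $\gamma\in\Sigma$ we then have $|\langle\gamma,w^j\alpha^\vee\rangle|\leq1$ unless $\gamma=\pm w^j\alpha$. Put $m=2$ if $-\alpha\in\Sigma$, and $m=1$ otherwise. Then
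\begin{equation}\label{E:lower}
\langle\gamma,w^j\alpha^\vee\rangle\geq-m\qquad\text{for all $j$ and all }\gamma\in\Sigma\cup\{0\}.
\end{equation}

We claim that some $\beta\in\Sigma$ satisfies $\langle\beta,\alpha^\vee\rangle=-m$ and $\langle\beta,N\alpha^\vee\rangle\leq0$. If $m=2$, take $\beta=-\alpha$ and use \eqref{E:positive}. Suppose $m=1$, and note that $\langle\beta,N\alpha^\vee\rangle/e$ is the average of $\langle\,\cdot\,,\alpha^\vee\rangle$ over $I\beta$. If the average over $I\alpha$ is zero, then $I\alpha$ contains a root that pairs negatively with $\alpha^\vee$, since $\alpha$ pairs positively. Otherwise this average is positive. The orbit $\Gamma\alpha$ has sum zero because $T$ is anisotropic, so another $I$-orbit in $\Gamma\alpha$ has negative average, and again contains such a root. This proves the claim.

The space $\bg^{\,c}=\bg^{\geq c}$ is stable under $\Tu$ by Lemma~\ref{L:loop}(1). So it contains a $\Tu$-eigenvector $Y$ with $Y_\beta\neq0$. Consider
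\[
(1-z^e)^m\Ad t_\alpha(z)\,Y=\sum_\gamma\ \prod_{j=0}^{e-1}(1-\zeta^jz)^{m+\langle\gamma,w^j\alpha^\vee\rangle}\,Y_\gamma.
\]
By \eqref{E:lower} this is a polynomial in $z$. Every $\gamma$ that occurs has $\gamma_I=\beta_I$, so its degree is $me+\langle\beta,N\alpha^\vee\rangle\leq me$. By Lemma~\ref{L:loop}(2) all of its coefficients lie in $\bg^{\geq c-m}$, and hence so does its value $Y'$ at $z=1$. The formula shows that $Y'_\beta\neq0$, and that $Y'$ has weight $-m$ under $\alpha^\vee$.

Now take $Z\in\bg^{\,c}$ with $Z_\alpha\neq0$. All other components of $Z$ have weight at most $1$ under $\alpha^\vee$. So the part of $\ad(Z)^mY'$ of weight $m$ is $\ad(Z_\alpha)^mY'$. Its component $\ad(Z_\alpha)^mY'_\beta$ is nonzero, since the structure constant involved is $\pm1$ or $\pm2$ and $p$ is odd. Thus $\bg^{\geq mc+c-m}\neq0$. As $c$ is the top degree, $mc-m\leq0$.
\end{proof}

\section{Mackey decomposition and unicity}\label{S:Mackey}

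For a vertex $y$ put $\M(y)=\Ind_{\KT_y}^{G_y}\kappa$. By Mackey theory,
\[
\Res_{G_y}\pi\cong\bigoplus_{g\in G_y\backslash G/\KT}{}^g\M(g^{-1}y).
\]
So every type for $\pi$ on a maximal compact subgroup is conjugate to a constituent of some \emph{Mackey component} $\M(y)$.

\begin{lemma}\label{L:Mackey}
Let $\tau$ be a representation of $G_y$.
\begin{enumerate}
\item If $\cind_{G_y}^G\tau\cong\pi$, then $\tau$ is a type, and it has multiplicity one in $\pi$.
\item Suppose $\tau$ is a type for $\pi$. Let $\eta$ be an irreducible representation of a compact open subgroup $H$. If $\eta$ and $\tau$ have a common constituent on $H_y$, then $\eta$ occurs in $\pi$.
\item Unicity holds for $\pi$ if and only if $\KT$ fixes every vertex $y$ for which $\M(y)$ contains a type.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Frobenius reciprocity. In (2), $\eta$ occurs in $\cind_{G_y}^G\tau$ by Mackey theory. This representation lies in the Bernstein block of $\pi$, so it is a direct sum of copies of $\pi$, the centre of $G$ being finite. For (3), the types on $G_y$ predicted by the conjecture are the summands ${}^g\M(g^{-1}y)$ for which $\KT$ fixes $g^{-1}y$. By (1), each of these occurs in no other summand.
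\end{proof}

\begin{proposition}\label{P:leading}
Suppose that $\M(y)$ contains a type.
\begin{enumerate}
\item If $\xi$ is a character of $T/T_{r_0}$ and $\overline\xi$ is trivial on $\KT_y$, then $\xi=1$. In particular $\KT=\KT_y\J$.
\item If $r_0\geq1$, then $T$ fixes $y$ to leading order.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau$ be the type; it has a constituent in common with $\kappa$ on $\KT_y$. Part (1) is \cite[Theorem 6.2]{LN}: by Lemma~\ref{L:Mackey}(2) the representation $\overline\xi\kappa$ occurs in $\pi$, so $\xi=1$ by Lemma~\ref{L:LN}. It follows that $T\subseteq G_yG_{x,0+}$.

Now let $0<a<r_0$, and let $\chi$ be any character of $G_{x,a}/G_{x,a+}$ that is trivial on $G_{x,a}\cap G_y$. On $\HH_a\cap G_y$ the type $\tau$ contains $\theta=\theta\chi$. So $\theta\chi$ occurs in $\Res_{\HH_a}\pi$, and $\chi$ is trivial on $T_a$ by Proposition~\ref{P:perturb}. Hence $T_a\subseteq G_yG_{x,a+}$.
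\end{proof}

Let $\delta>0$ be the least nonzero value of $|\psi(y)|$, where $y$ runs over the vertices of an apartment and $\psi$ over its affine roots. If $G$ is compact, put $\delta=1$.

\begin{theorem}\label{T:unicity}
Assume \textup{(H1)}. If $r_0\geq1$ and $r_0>2-2\delta$, then $\pi$ satisfies the conjecture of unicity of types. In particular it does so whenever $r_0\geq2$.
\end{theorem}

\begin{proof}
Suppose that $\M(y)$ contains a type. Then $c(y)\leq1$, by Proposition~\ref{P:leading} and Theorem~\ref{T:radius}. In an apartment containing $x$ and $y$, let $\psi$ be an affine root with $\psi(x)\geq s_0$. Then $\psi(y)\geq s_0-1>-\delta$, so $\psi(y)\geq0$. Therefore $G_{x,s_0}\subseteq G_y$, and $\KT_y=T_y(\KT\cap G_{x,s_0})$. For any character $\xi$ of $T/T_y$, the character $\overline\xi$ is then trivial on $\KT_y$, so $\xi=1$ by Proposition~\ref{P:leading}(1). Thus $T$, and hence $\KT$, fixes $y$. Apply Lemma~\ref{L:Mackey}(3).
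\end{proof}

If $\mathbf G$ is split and almost simple, then $1/\delta$ is the largest coefficient of the highest root. The theorem then applies in the following ranges.
\[
\begin{array}{c|c|c|c|c}
A_n&B_n,\ C_n,\ D_n&G_2,\ E_6&F_4,\ E_7&E_8\\ \hline
r_0\geq1&r_0>1&r_0>4/3&r_0>3/2&r_0>5/3
\end{array}
\]

\section{The classification of types}\label{S:classification}

In this section we assume (H2) and $r_0\geq1$. Put $P=G_{x,0+}$.

We take $p>4h$, $p>[F:\Q_p]\dim\mathbf G$ and $(p-1)\ep\geq\nu(p)+3$; in particular $p>2e$ and $p>1/\ep$. We also take $p$ large enough for two standard facts. The first is that $\exp\colon\g_{x,a}\to G_{x,a}$ is a bijection for $a>0$, which obeys the Campbell--Hausdorff formula and induces the Moy--Prasad isomorphisms, and likewise for each $G^i$ (compare \cite[Appendix B]{DR}). The second concerns the Killing form $B$. For a lattice $L$ put $L^\perp=\{Y\in\g\mid\Lambda(B(Y,L))=1\}$; then $\g_{y,a}^\perp=\g_{y,(-a)+}$ for all $y$ and $a$ \cite[\S4]{AR}.

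Every open subgroup $U$ of $P$ is now a torsion-free $p$-adic analytic pro-$p$ group of dimension less than $p$. So $\lu=\log U$ is a Lie lattice of index $[P:U]$ in $\g_{x,0+}$ \cite{GK}, and the orbit method holds in the following form \cite{GS}. The irreducible characters of $U$ correspond bijectively to the $U$-orbits $\Omega\subseteq\g/\lu^\perp$, and are given by
\[
g\longmapsto|\Omega|^{-1/2}\sum_{Y\in\Omega}\Lambda(B(Y,\log g)).
\]
The stabilizer of $Y+\lu^\perp$ in $U$ is $\exp\{Z\in\lu\mid[Y,Z]\in\lu^\perp\}$. Write $\sigma(U,Y)$ for the representation attached to the orbit of $Y$. For $U_1\subseteq U$, the formula shows that $\sigma(U_1,Y_1)$ occurs in $\sigma(U,Y)$ if and only if some $U$-conjugate of $Y$ lies in $Y_1+\lu_1^\perp$.

Each $\phi_i$ is trivial on the intersection of $G^i_{x,0+}$ with the derived group of $G^i$ \cite[\S3.5]{Kaletha}. Identifying $\g$ with its dual by $B$, we may therefore choose the generic element $X_i$ in the centre of $\g^i$ so that $\hat\phi_i=\Lambda(B(X_i,\log(\cdot)))$. Put $X=\sum_iX_i\in\lt$. A root $\alpha$ of $G^{i+1}$ that is not a root of $G^i$ has $\nu(d\alpha(X))=-r_i$. We have $\theta=\sigma(\HH,X)$, so $\Res_\J\kappa=\sigma(\J,X)$ by (Y2). Let
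\[
\rho=\Ind_\KT^{TP}\kappa.
\]
Its restriction to $P$ is irreducible by (Y3), and so equals $\sigma(P,X)$.

Let $\pr\colon\g\to\lt$ be the projection along the root spaces. Let $A\in\End_F(\g)$ be zero on $\lt$ and inverse to $\ad X$ on $\ker(\pr)$. Then $Y=\pr Y+A[X,Y]$ for all $Y$, and $A\g_{x,a}\subseteq\g_{x,a+1}$. So the stabilizer of $X+\g_{x,0}$ in $P$ is $\exp\lr$, where
\begin{equation}\label{E:radical}
\lr=\{Y\in\g_{x,0+}\mid[X,Y]\in\g_{x,0}\}\subseteq\lt_{0+}+\g_{x,1}.
\end{equation}

From now on $y$ is a vertex with $c(y)\leq1$, and $U=P_y$. Then
\[
\lu=\g_{x,0+}\cap\g_{y,0},\qquad\lu^\perp=\g_{x,0}+\g_{y,0+}\subseteq\g_{x,\ep-1}.
\]
Indeed, $G_y$ and $\g_{y,0}$ are the stabilizers of the filtration $(\g_{y,a})_a$ under $\Ad$ and $\ad$. In the series for $\exp$ and $\log$, the terms of degree less than $p$ have integral coefficients. The other terms raise the depth at $x$ by at least $2$, so they preserve that filtration by \eqref{E:close}.

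\begin{lemma}\label{L:integral}
If $y\in\buil^T$, then $A\g_{y,0+}\subseteq\g_{y,0+}$.
\end{lemma}

\begin{proof}
A function $f\colon\Phi\cup\{0\}\to E$ acts on $\g\otimes E$, by the scalar $f(\beta)$ on the weight space of $\beta$. Let $R$ be the $\OO_E$-algebra of those $f$ that preserve $\g_{y,0+}\otimes\OO_E$. Fix $\alpha\in\Phi$, and let $1_\alpha$ be the indicator function of $\{\alpha\}$. Put $l=2e$ if $\alpha_I=0$ and $l=2e-1$ otherwise. We claim that $\varpi_E^l1_\alpha\in R$.

Define functions $f_n$ with values in $\OO_E$ by
\[
\sum_{n\geq0}f_n(\beta)z^n=\prod_{j=0}^{e-1}(1-\zeta^jz)^{2-\langle\beta,w^j\alpha^\vee\rangle}.
\]
For $n\geq1$ let $Y_n=\sum_jw^j\alpha^\vee\otimes\zeta^{jn}\varpi_E^n\in X_*\otimes E$. It is fixed by $I$ and has positive depth, so it lies in $\lt_{0+}\otimes\OO_{E^I}$. As $\lt_{0+}\subseteq\g_{y,0}$, the function $\beta\mapsto d\beta(Y_n)$ belongs to $R$. Now
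\[
\sum_{n\geq0}\varpi_E^nf_n(\beta)z^n=(1-\varpi_E^ez^e)^2\exp\Bigl(\sum_{n\geq1}d\beta(Y_n)\frac{z^n}n\Bigr),
\]
so $\varpi_E^nf_n\in R$ for $n<p$. By Lemma~\ref{L:norm} and $q>4h$, a weight $\beta\in\Phi\cup\{0\}$ agrees with $\alpha$ on $\Tu(k)$ if and only if $\beta_I=\alpha_I$. Averaging over the lift of $\Tu(k)$ to $T$, whose order is prime to $p$, shows that $R$ contains the indicator function $\iota$ of $\{\beta\mid\beta_I=\alpha_I\}$. Thus $f=\iota\sum_{n\leq l}f_n$ has integral values and $\varpi_E^lf\in R$.

Suppose that $\beta_I=\alpha_I$ and $|\beta|\leq|\alpha|$. Then the product defining $f_n(\beta)$ is a polynomial, of degree $2e-\langle\alpha,N\alpha^\vee\rangle\leq l$ by \eqref{E:positive}. So $f(\beta)$ is its value at $z=1$, which is a unit if $\beta=\alpha$ and is zero otherwise. Hence $f$ is a unit multiple of $1_\alpha$ plus an integral combination of the $1_\beta$ with $|\beta|>|\alpha|$ and $\beta_I=\alpha_I$. The claim follows by downward induction on $|\alpha|$.

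We have $A=\sum_\alpha d\alpha(X)^{-1}1_\alpha$, and each coefficient has valuation at least $1$. If equality holds, then $r_0=1$ and $d\alpha(\varpi X_0)$ is a unit. The reduction of $\varpi X_0\in\lt_0$ lies in $X_*^I\otimes\bar k$, so then $\alpha_I\neq0$. In all cases the claim gives $\varpi_E^{e-1}A\in R$. So the matrix of $A$ in a basis of $\g_{y,0+}$ has entries of valuation greater than $-1$. These entries lie in $F$, so they are integral.
\end{proof}

\begin{proposition}\label{P:existence}
Let $y$ be a vertex of $\buil^T$.
\begin{enumerate}
\item The representation $\sigma(U,X)$ occurs exactly once in $\rho$. Its space carries a representation $\sigma_y$ of $TU$, and $\Ind_{TU}^{TP}\sigma_y\cong\rho$.
\item The representation $\tau_y=\Ind_{TU}^{G_y}\sigma_y$ satisfies $\cind_{G_y}^G\tau_y\cong\pi$. It is a type, and it is contained in $\M(y)$.
\item If $g\in P$ and $\sigma(U,{}^gX)\cong\sigma(U,X)$, then $g\in U$.
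\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem~\ref{T:radius} we have $c(y)\leq1$. Let $\lu'=\{Y\in\g_{x,0+}\mid[X,Y]\in\lu^\perp\}$. This is the orthogonal of $\lu$ for the alternating pairing $\Lambda(B(X,[\,\cdot\,,\cdot\,]))$ on $\g_{x,0+}$, whose radical is $\lr$. For $Y\in\lu'$, Lemma~\ref{L:integral} and \eqref{E:close} give
\[
Y=\pr Y+A[X,Y]\in\lt_{0+}+\g_{x,1}+\g_{y,0+}\subseteq\g_{y,0}.
\]
So $\lr\subseteq\lu'\subseteq\lu$, and $[\lu':\lr]=[\g_{x,0+}:\lu]=[P:U]$. It follows that
\[
\dim\rho=[\g_{x,0+}:\lr]^{1/2}=[P:U]\,[\lu:\lu']^{1/2}=[P:U]\dim\sigma(U,X).
\]
As $\sigma(U,X)$ occurs in $\sigma(P,X)$, it induces to $\sigma(P,X)$, and occurs there once. The torus $T$ normalizes $U$ and fixes $X$, so it preserves the corresponding subspace. Comparing dimensions again gives (1).

The first statements of (2) follow by transitivity of induction and Lemma~\ref{L:Mackey}(1). Both $\sigma(U,X)$ and $\kappa$ contain $\sigma(U\cap\J,X)$. So $\sigma_y$ lies in the summand $\Ind_{\KT_y}^{TU}\kappa$ of $\Res_{TU}\rho$, and $\tau_y\subseteq\M(y)$.

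Finally, $\exp\lu'$ preserves $X+\lu^\perp$. It acts transitively on the cosets of $\g_{x,0}$ in this set, since there are $[P:U]=[\lu':\lr]$ of them. So in (3) the coset ${}^gX+\g_{x,0}$ is $U$-conjugate to $X+\g_{x,0}$, whence $g\in U\exp\lr=U$.
\end{proof}

The next lemma goes in the opposite direction.

\begin{lemma}\label{L:converse}
Suppose $c(y)\leq1$, and that some type for $\pi$ on $G_y$ contains $\sigma(U,X)$. Then every element of $X+\lu^\perp$ is $P$-conjugate to $X$ modulo $\g_{x,0}$, and $\lt_{0+}\subseteq\lu$.
\end{lemma}

\begin{proof}
Consider polynomials $X+\sum_{j\geq1}z^jZ_j$ with $Z_j\in\g_{x,j\ep-1}$, the coefficients being taken modulo $\g_{x,0}$. Their degree is less than $1/\ep$. Suppose $Z_j\in\lt$ for $j<n$, and put $W=AZ_n\in\g_{x,n\ep}$. Then $[W,X]=\pr Z_n-Z_n$. So conjugation by $\exp(z^nW)$ gives a polynomial of the same kind, with the same coefficients in degrees below $n$, and with coefficient $\pr Z_n$ in degree $n$.

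Let $Z\in\lu^\perp$, and apply this repeatedly to $X+zZ$. We obtain a polynomial $Y(z)$ of degree less than $1/\ep$, with coefficients in $\lt_{\ep-1}$ and linear coefficient $\pr Z$, such that $X+zZ$ is $P$-conjugate to $X+Y(z)$ modulo $\g_{x,0}$ for every $z\in\OO$.

Fix $z\in\OO$. The representation $\sigma(P,X+Y(z))=\sigma(P,X+zZ)$ contains $\sigma(U,X)$, so it occurs in $\pi$ by Lemma~\ref{L:Mackey}(2). Let $\xi$ be a character of $T$ that equals $\Lambda(B(Y(z),\log(\cdot)))$ on $T_{0+}$. It is trivial on $T_1\supseteq T_{r_0}$, and $\sigma(P,X+Y(z))$ contains the character $\theta\overline\xi$ of $\HH$. By Corollary~\ref{C:twist}, $Y(z)\in\lt_0$. Taking $z=1$ proves the first statement.

Since $q$ exceeds the degree of $Y$, Lagrange interpolation shows that all coefficients of $Y$ lie in $\lt_0$. So $\pr Z\in\lt_0$, and $B(Z,\lt_{0+})\subseteq\PP$. This holds for all $Z\in\lu^\perp$, so $\lt_{0+}\subseteq\lu$.
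\end{proof}

\begin{theorem}\label{T:classification}
Assume \textup{(H2)} and $r_0\geq1$. For each vertex $y$ of $\buil^T$ the Mackey component $\M(y)$ contains a type $\tau_y$ with $\cind_{G_y}^G\tau_y\cong\pi$. The map $y\mapsto(G_y,\tau_y)$ is a bijection from the vertices of $\buil^T$ to the $G$-conjugacy classes of types for $\pi$ on maximal compact subgroups. The type $\tau_y$ is conjugate to one induced from $(\KT,\kappa)$ if and only if $\KT$ fixes $y$.
\end{theorem}

\begin{proof}
The first statement is Proposition~\ref{P:existence}(2).

For injectivity, let $y=gy'$ be vertices of $\buil^T$ with $\tau_y\cong{}^g\tau_{y'}$. This type has multiplicity one in $\pi$ and occurs in both $\M(y)$ and ${}^g\M(y')$. So $g\in G_y\KT=G_y\J$, and we may assume $g\in P$. Then $\sigma_y$ and ${}^g\sigma_{y'}$ are irreducible subrepresentations of $\Res_{TU}\rho$ that induce to $\tau_y$. As $\Ind_{TU}^{G_y}\rho$ embeds in $\pi$, they coincide. Proposition~\ref{P:existence}(3) gives $g\in U$, so $y'=y$.

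For surjectivity, let $y$ be any vertex and $\tau\subseteq\M(y)$ a type. Put $Q=(TP)_y$. By Proposition~\ref{P:leading} and Theorem~\ref{T:radius}, we have $QP=TP$ and $c(y)\leq1$. Since $\Ind_{\KT_y}^Q\kappa\subseteq\Res_Q\rho$, the representations $\tau$ and $\rho$ have a common irreducible constituent $\eta$ on $Q$. These properties persist when $(y,\tau,\eta)$ is conjugated by an element of $P$. After such a conjugation, $\eta$ contains $\sigma(U,X)$.

The group $Q$ stabilizes $\sigma(U,X)$. Otherwise Clifford theory gives $\eta\cong\xi\eta$ for a nontrivial character $\xi$ of the abelian group $Q/U=T/T_{0+}$. Then $\xi\rho$ occurs in $\pi$ by Lemma~\ref{L:Mackey}(2), contrary to Lemma~\ref{L:LN}.

So the stabilizer of the coset $X+\lu^\perp$ in $Q$ maps onto $T/T_{0+}$. By the Schur--Zassenhaus theorem it contains a finite group $C$, of order prime to $p$, with $CP=TP$. Averaging over $C$ gives a $C$-fixed element of $X+\lu^\perp$, and by Lemma~\ref{L:converse} this element is $P$-conjugate to $X$ modulo $\g_{x,0}$. After a second conjugation we may thus assume both that $\eta$ contains $\sigma(U,X)$ and that $C\subseteq G_y$ fixes $X+\g_{x,0}$. Since $T\subseteq CP$ and $T$ fixes $X$, we get $T\subseteq C\exp\lr$. By Lemma~\ref{L:converse}, \eqref{E:radical} and \eqref{E:close}, we have $\lr\subseteq\lu$. Hence $y\in\buil^T$. Now $Q=TU$ and $\eta\cong\sigma_y$, so $\tau\cong\tau_y$.

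If $\KT$ fixes a vertex $y$, then $y\in\buil^T$ and $\tau_y=\M(y)=\Ind_\KT^{G_y}\kappa$. The last statement therefore follows from injectivity.
\end{proof}

\begin{cor}\label{C:criterion}
Assume \textup{(H2)} and $r_0\geq1$. Then unicity holds for $\pi$ if and only if $\KT$ fixes $\buil^T$ pointwise. Strong unicity holds if and only if no two vertices of $\buil^T$ are $G$-conjugate.
\end{cor}

\section{The failure of unicity}\label{S:failure}

Our first two counterexamples come from the Heisenberg representation in $\kappa$. They require neither (H1) nor (H2).

\begin{lemma}\label{L:hyperplane}
Let $y$ be a vertex fixed by $T\HH$, and suppose that $\J_y/\HH$ is a $k$-hyperplane of $\J/\HH$. Then $\M(y)$ contains a type, and unicity fails for $\pi$.
\end{lemma}

\begin{proof}
Let $\mathsf N/\HH$ be the line orthogonal to this hyperplane. The group $\mathsf N$ lies in $\J_y$ and is normal in $\KT=T\J$. Since a line is isotropic, $\theta$ has $q$ extensions to $\mathsf N$. By (Y2) the group $\J/\J_y$ permutes them simply transitively, so they all occur in $\kappa$. The group $T/T_{0+}$ acts affinely on this set. Its order is prime to $p$, so it fixes some extension $\chi$. The stabilizer of $\chi$ in $\KT$ is then $T\J_y=\KT_y$. By Clifford theory $\kappa=\Ind_{\KT_y}^\KT\eta$, where $\eta$ is the $\chi$-eigenspace. So the subrepresentation $\Ind_{\KT_y}^{G_y}\eta$ of $\M(y)$ induces to $\pi$. As $\KT$ does not fix $y$, Lemma~\ref{L:Mackey} gives the result.
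\end{proof}

For classical groups we describe points of $\buil$ by additive norms $v$ on the natural module $V$, and we write $V_a=\{u\mid v(u)\geq a\}$. In each example below, tameness ensures that the given norm is split by the eigenlines of $T$ after extension of scalars. It therefore represents $x$.

\begin{example}\label{Ex:Sp}
Let $n\geq4$ be a power of $2$, and put $e_1=2n$ and $e_2=n$. For $i=1,2$ let $V^i=F(\varpi_i)$, where $\varpi_i^{e_i}=\varpi$, with the involution $\overline{\varpi}_i=-\varpi_i$. Give $V^i$ the symplectic form $\Tr(\varpi_iu\overline{u'})$ and the self-dual norm $v(u)=\nu(u)+1/(2e_i)$. Let $V=V^1\oplus V^2$ and $G=\Sp(V)\cong\Sp_{3n}(F)$. Let $T=T^1\times T^2$, where $T^i=\{t\in V^i\mid t\bar t=1\}$. The point $x$ is the sum of the two norms. Its values on $V^1$ are the odd multiples of $1/(4n)$, and its values on $V^2$ are the odd multiples of $1/(2n)$.

Take $d=2$ and $G^1=T^1\times\Sp(V^2)$. Let $\phi_1$ be a character of $T^1$ represented by $\varpi_1^{3-2n}$ under the trace form, and $\phi_0$ a character of $T^2$ represented by $\varpi_2^{3-n}$. The exponents are odd and the $e_i$ are powers of $2$. So both elements are skew, and the conjugates of each have distinct leading terms. We thus have a toral datum, with
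\[
r_0=1-\frac3n,\qquad r_1=1-\frac3{2n}.
\]

Let $L=V^1_0\oplus V^2_{1/2}$. Its dual lattice with respect to $\PP$ is $V^1_0\oplus V^2_{-1/2}$, which lies between $L$ and $\varpi^{-1}L$. So the stabilizer of $L$ is $G_y$ for a vertex $y$, and it contains $G^1_x$. Put $a=\frac1{4n}$ and $b=\frac12-\frac1{2n}$. Then
\[
L\subseteq V_a,\qquad L\cap V_b=V_{b+},\qquad b-a=s_1.
\]
Hence $G_{x,s_1+}$ preserves $L$, and $T\HH$ fixes $y$. An element $g\in G_{x,s_1}$ preserves $L$ if and only if $g-1$ induces the zero map from the line $V_a/V_{a+}$ to the line $V_b/V_{b+}$. This is one $k$-linear condition on $\g_{x,s_1:s_1+}$. It is nontrivial, because the off-diagonal part of $\mathfrak{sp}(V)$ is isomorphic to $\Hom_F(V^1,V^2)$, compatibly with the filtrations. So $\J_y/\HH$ is a hyperplane, and unicity fails by Lemma~\ref{L:hyperplane}.
\end{example}

The same phenomenon occurs in rank two, with a datum of length one.

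\begin{example}\label{Ex:G2}
Let $G=G_2(F)$, with $p\geq5$ and $q\equiv2\pmod3$. Let $T$ be the norm-one torus of $F(\varpi^{1/3})$, inside the subgroup $\SL_3(F)$ generated by the long root groups. As $k$ has no nontrivial cube root of unity, $T=T_{1/3}$. Under the trace form, $\varpi^{-2/3}\in\lt$ takes a value of valuation $-2/3$ on every coroot of $G_2$. It therefore gives a datum with $d=1$ and $r_0=2/3$, for which $\KT=\J=G_{x,1/3}$ and $\HH=TG_{x,1/3+}$.

Let $\alpha_1$ and $\alpha_2$ be the long and the short simple root, and let $\alpha_0=1-2\alpha_1-3\alpha_2$. The point $x$ is the barycentre of an alcove of $\SL_3$, so we may take $\alpha_0(x)=\alpha_1(x)=\frac13$ and $\alpha_2(x)=0$. The space $\g_{x,1/3:1/3+}$ is the sum of the lines for $\alpha_0$ and for $\alpha_1+j\alpha_2$, $0\leq j\leq3$. Under the group $\SL_2(k)$ attached to $\alpha_2$, the last four lines form the space of binary cubic forms.

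The line $\lt_{1/3:1/3+}$ is spanned by $\varpi^{1/3}$, whose nonzero components are those for $\alpha_0$, $\alpha_1$ and $\alpha_1+3\alpha_2$. Its cubic form is thus $au_1^3+bu_2^3$, which has a zero in $\mathbb P^1(k)$ because cubing is bijective on $k$. After conjugating the datum by an element of $G_x$, we may assume that $\lt_{1/3:1/3+}$ has no component along $\alpha_1$.

Reflect the fundamental alcove in the wall of $\alpha_1$, and let $y$ be the vertex of the new alcove that is not on this wall. The only affine root $\psi$ with $\psi(x)>0>\psi(y)$ is $\alpha_1$. So $\J_y$ is the preimage of the hyperplane of $\g_{x,1/3:1/3+}$ on which the $\alpha_1$-component vanishes. It contains $T\HH$, and unicity fails by Lemma~\ref{L:hyperplane}.
\end{example}

The last two examples show that the constants $2$ and $1$ in Theorems~\ref{T:unicity} and \ref{T:classification} are optimal. They share the following setting.

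Let $m,n\geq2$ be coprime, and let $F=\Q_p$ with $p$ large. Let $D$ be a central division algebra of degree $n$ over $F$, with uniformizer $\Pi$ and an unramified subfield $F_n$ of degree $n$. Put $F'=F(\varpi^{1/m})$. Let $V=F'\otimes_FD$, a right $D$-vector space, and let $G=\SL_D(V)\cong\SL_m(D)$. Let $T$ be the norm-one torus of the field $F'\otimes F_n$, acting on the left. The point $x$ is the tensor product of the valuations of $F'$ and $D$. The lattice $L=\OO_{F'}\otimes\OO_D$ defines a vertex $y\in\buil^T$.

Each nonzero quotient $V_a/V_{a+}$ is a line over the residue field of $D$. The values of $v$ on $L$ form the monoid generated by $1/m$ and $1/n$. The largest element of $\frac1{mn}\Z$ outside this monoid is
\[
s=1-\frac1m-\frac1n.
\]
So $G_{x,s+}$ fixes $y$, and $g\in G_{x,s}$ fixes $y$ if and only if $g-1$ induces the zero map $V_0/V_{0+}\to V_s/V_{s+}$. Every linear map between these lines is induced by a transvection in $G_{x,s}$, one that adds a multiple of $\varpi^{(m-1)/m}\otimes\Pi^{-1}$ to $1\otimes1$. In particular $G_{x,s}$ does not fix $y$.

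Let $u\in F_n$ be a root of unity of order $q^n-1$. As $p$ is large, $u^m$ has $n$ distinct conjugates. For $j>0$ prime to $m$, the element $X=\varpi^{-j/m}\otimes u$ has trace zero, and its $mn$ conjugates have distinct leading terms. It gives a toral datum with $d=1$ and $r_0=j/m$.

\begin{example}\label{Ex:below2}
Let $m\geq6$ be prime to $5$, and take $n=m-1$ and $j=2m-5$. Then $r_0=2-5/m\geq1$ and $s_0=1-\frac5{2m}\leq s$. So $\KT\supseteq G_{x,s}$ does not fix the vertex $y\in\buil^T$. By Corollary~\ref{C:criterion}, unicity fails.
\end{example}

\begin{example}\label{Ex:below1}
Let $m\geq3$ be odd, and take $n=2$ and $j=m-2$, so that $r_0=1-2/m$ and $s_0=s$. We show that $\M(y)$ contains no type, although $y\in\buil^T$. Here $T\HH$ fixes $y$ and $\J_y/\HH$ has codimension two. Let $W$ be its orthogonal plane.

We first check that $W$ is nondegenerate and that $T$ acts on it nontrivially. Identify $\End_D(V)\otimes F_2$ with $\End_{F_2}(V)$. We have $V=V'\oplus V''$, where $V'=F'\otimes F_2$ and $V''=F'\otimes\Pi F_2$, each with the basis given by the powers of $\varpi^{1/m}$. Over the residue field of $F_2$, the two conditions defining $\J_y$ are the trace pairings with matrix units $Z\colon V'\to V''$ and $Z'\colon V''\to V'$, scaled to have depth $-s$. So $W$ is spanned by the classes of $\ad(X)^{-1}Z$ and $\ad(X)^{-1}Z'$, whose symplectic pairing is the reduction of $\pm\Tr(Z'\ad(X)^{-1}Z)$. Writing $\bar u$ for the conjugate of $u$, we have
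\[
\ad(X)^{-1}Z=\frac{\varpi^j}{\bar u^m-u^m}\sum_{i=0}^{m-1}X^iZX^{m-1-i}.
\]
Since $X$ permutes the basis lines of $V'$ and of $V''$ cyclically, each of the $m$ scaled matrix units $V'\to V''$ of depth $s$ appears here with a unit coefficient. So the pairing is nonzero. An element $t\in F_2$ of norm one lies in $T$ and multiplies $Z$ by $\bar t/t$, so $T$ acts nontrivially on $W$.

Suppose now that a type on $G_y$ has an irreducible constituent $\eta$ in common with $\kappa$ on $\KT_y$. By Lemma~\ref{L:Mackey}(2) and Corollary~\ref{C:twist}, $\Ind_{\KT_y}^\KT\eta$ is a multiple of $\kappa$. So $\eta$ has multiplicity $q^2\dim\eta/\dim\kappa$ in $\kappa$. As $\J_y/\HH$ is nondegenerate, the irreducible representation of $\J_y$ containing $\theta$ has dimension $(\dim\kappa)/q$, which is thus a lower bound for $\dim\eta$. It follows that $\Res_{\KT_y}\kappa$ is the sum of $q$ copies of $\eta$, and that $\eta$ is irreducible on $\J_y$. So every operator that commutes with $\kappa(\J_y)$ commutes with $\kappa(T)$. Applied to $\kappa(g)$ for $g$ in the preimage of $W$, this says that $T$ acts trivially on $W$, a contradiction.
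\end{example}

\end{document}
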